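\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\mc{\mathcal}
\def\d{\delta}
\def\PL{\operatorname{PL}}

\title{Heilbronn's triangle problem in four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every set of $n$ points in $[0,1]^4$ spans a triangle of area $O(n^{-1/2-c})$, where $c>0$ is an absolute constant. This is the first improvement on the pigeonhole bound in dimension four. It follows from a power saving in the four-dimensional point-line problem, which answers a question of Maldague, Wang and Zakharov. The main new ingredient is an incidence theorem in $\R^4$: if a nowhere dense union of $\d$-tubes contains more than a one-dimensional family of directions at each point, then the tubes concentrate in hyperplanes.
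\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta_{3,d}(n)$ be the largest $\Delta$ for which some $n$ points of $[0,1]^d$ span only triangles of area at least $\Delta$. Heilbronn's triangle problem asks for the order of this function. In the plane, Roth \cite{Roth} obtained the first power saving over the easy bound $n^{-1}$. Koml\'os, Pintz and Szemer\'edi \cite{KPS81} reached $n^{-8/7+o(1)}$, and Cohen, Pohoata and Zakharov \cite{CPZ} reached $n^{-7/6+o(1)}$. The lower bound $n^{-2}\log n$ of \cite{KPS82} was recently improved by a small power \cite{OAI1}.

In higher dimensions, random sets and the pigeonhole principle give
\[
n^{-2/(d-1)}\lesssim \Delta_{3,d}(n)\lesssim n^{-2/d},
\]
and Lefmann \cite{Lef} gained a logarithmic factor on the left. Maldague, Wang and Zakharov \cite{MWZ} improved the upper bound by a power of $n$ when $d=3$. To our knowledge, the order of the upper bound has not been improved for any $d\ge4$. We do so for $d=4$.

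\begin{theorem}\label{thm:triangles}
There are absolute constants $c,C>0$ such that any $n\ge3$ points in $[0,1]^4$ span a triangle of area at most $Cn^{-1/2-c}$.
\end{theorem}

As in \cite{CPZ,MWZ}, this comes from a result on point-line pairs.

\begin{theorem}\label{thm:main}
There are absolute constants $\gamma,C>0$ with the following property. Let $n\ge2$, let $p_1,\ldots,p_n\in[0,1]^4$, and let $\ell_i$ be a line through $p_i$. If $d(p_i,\ell_j)\ge\d$ for all $i\ne j$, then $n\le C\d^{-4+\gamma}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:triangles}]
Repeated use of the pigeonhole principle gives $\gtrsim n$ disjoint pairs $\{p_i,q_i\}$ with $|p_i-q_i|\lesssim n^{-1/4}$. Let $\ell_i$ be the line through $p_i$ and $q_i$. By Theorem \ref{thm:main}, $d(p_i,\ell_j)\lesssim n^{-1/(4-\gamma)}$ for some $i\neq j$. The triangle $p_ip_jq_j$ then has area $\lesssim n^{-1/4-1/(4-\gamma)}$.
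\end{proof}

Following \cite{MWZ}, let $\PL_d(\gamma)$ be the statement that such configurations in $[0,1]^d$ satisfy $n\le\d^{-d+\gamma-o(1)}$. We will use the two cases known before.

\begin{theorem}[\cite{CPZ} for $d=2$, \cite{MWZ} for $d=3$]\label{thm:low}
There is $\gamma_0>0$ such that, for $d\in\{2,3\}$, every point-line configuration in $[0,1]^d$ with $d(p_i,\ell_j)\ge\d$ for $i\ne j$ has $O(\d^{-d+\gamma_0})$ elements.
\end{theorem}

In fact \cite{CPZ} proves $\PL_2(1/2)$, and Pohoata \cite{Poh} showed that this is sharp. Hunter, Pohoata, Verstra\"ete and Zhang \cite{HPVZ} showed that no fixed $\gamma>0$ works in all dimensions. The problem of proving $\PL_4(\gamma)$ for some $\gamma>0$ was posed in \cite{MWZ} and is recorded as open in \cite{HPVZ}. The argument of \cite{MWZ} uses the fact that the high-low inequality of Guth, Solomon and Wang \cite{GSW} fails only marginally in $\R^3$. In $\R^4$ it fails by a full power of $\d$.

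Our replacement is Theorem \ref{thm:hyperplane}. It is a discretized relative of Severi's theorem that a threefold carrying a four-parameter family of lines is flat. Zahl \cite{Zahl} proved a discretized Severi theorem for tubes near an algebraic hypersurface. Here there is no algebraic structure to begin with. We instead take random hyperplane sections, as in the classical theory, and apply the three-dimensional Kakeya theorem of Wang and Zahl \cite{WZ} in each section. Planes spanned by crossing tubes also appear in the planebrush argument of Katz and Zahl \cite{KZ}, and Rai Choudhuri \cite{RC} applies \cite{WZ} inside polynomial grains in $\R^4$. We do not use the recently announced four-dimensional Kakeya theorem \cite{OAI2}.

The proof is by compactness and gives no numerical value of $\gamma$. The cases $d\ge5$ remain open.

Section \ref{sec:overview} outlines the argument. Section \ref{sec:incidence} proves the incidence theorem, and Section \ref{sec:highlow} proves a local high-low inequality. Section \ref{sec:prep} sets up the multiscale notation, and Section \ref{sec:proof} proves Theorem \ref{thm:main}.

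\subsection{Notation}
We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if also $B\lesssim A$. Most statements concern a sequence of objects with a parameter $N\to\infty$. We write $A\lessapprox B$ for $A\le N^{o(1)}B$, and $A\approx B$ if also $B\lessapprox A$. The $o(1)$ is uniform over the cubes, lines and scales involved.

Cardinality is $\#$, Lebesgue measure is $|\cdot|$, and $D(v,r)$ is a ball. Cubes and intervals are dyadic, while boxes may have any orientation. The last coordinate is called time. A line is the graph of $\ell(t)=a+tb$, and $b=b(\ell)$ is its \emph{slope}.

\section{Proof overview}\label{sec:overview}

Rescale so that $\d=1$ and the cube has side $N$, and suppose there are about $N^4$ point-line pairs. Then about $N$ lines pass through a typical unit cube that is met by the lines. We want to show that the lines are spread so evenly that they must come close to other marked points.

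There are two natural ways for $N^4$ lines to avoid half of the cube. They can lie in a family of parallel hyperplanes, or in a family of level sets of $v_1v_2-v_3t$. The first possibility is excluded by the three-dimensional theorem. The second shows no concentration in hyperplanes, and it has exactly $N$ lines through each point. So our problem sits at a threshold, and the proof has three parts.

First, above the threshold only hyperplanes matter. If the directions at a point form a set of dimension $1+\varepsilon$, then a random hyperplane section retains a set of dimension $\varepsilon$. By the Wang--Zahl theorem, the lines in the section are grouped in planes. We fill these planes with new lines and apply the same argument again, which produces hyperplanes.

Second, we move off the threshold. The lines in a thick tube form a smaller point-line configuration, which for a suitable choice of scale has few directions. Lemma \ref{lem:few} shows that such a configuration has less than the maximal multiplicity. So crossings at very small angles are rarer than in the quadric example, and crossings at larger angles must be more frequent. This puts us above the threshold.

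Third, the first two parts imply that lines with slope in a small cube fill space almost uniformly. The high-low method then finds a line that passes near another marked point.

In $\R^5$, a quadric has a two-dimensional family of lines through each point, while a configuration still supplies only a one-dimensional family. This is where the argument stops.

\section{Incidence estimates}\label{sec:incidence}

In this section $N=1/\d$, and lines have bounded $a,b$ and are restricted to $t\in[0,1]$. A cube or line is \emph{near} a plane or hyperplane if it lies in its $\d^{1-o(1)}$-neighbourhood.

Let $E$ be a set of $\d$-cubes in a bounded part of $\R^3\times[0,1]$. We call $E$ \emph{sparse} if for every $\zeta\in(0,1)$ there is $\kappa>0$ such that, for small $\d$, every ball of radius $\rho=\d^{1-\zeta}$ meets at most $\d^{\kappa}(\rho/\d)^4$ cubes of $E$.

Let $\nu$ be a probability measure on lines, and let $Y$ be a set of pairs $(\ell,t)$ whose points $(\ell(t),t)$ lie in cubes of $E$. For $Q\in E$ define a measure on slopes by
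\[
\sigma_Q(V)=\#E\cdot(\nu\times dt)\{(\ell,t)\in Y:\ (\ell(t),t)\in Q,\ b(\ell)\in V\}.
\]
For fixed $\varepsilon\in(0,1]$, we call $(\nu,Y)$ \emph{$\varepsilon$-broad on $E$} if $(\nu\times dt)(Y)\gtrapprox1$ and
\begin{equation}\label{eq:broad}
\sigma_Q(D(b,r))\lessapprox r^{1+\varepsilon}\qquad\text{for all }Q,\ b\text{ and }r\ge\d .
\end{equation}
In particular $\sigma_Q$ has total mass $\lessapprox1$, and it gives mass $\lessapprox r^\varepsilon$ to the $r$-neighbourhood of any line in slope space.

\begin{theorem}\label{thm:hyperplane}
If $E$ is sparse and $(\nu,Y)$ is $\varepsilon$-broad on $E$, then there is a hyperplane $H$ with
\[
\nu\{\ell:\ \ell\text{ is near }H\}\gtrapprox \d^{-3}/\#E .
\]
\end{theorem}

The quadric $v_1v_2=v_3t$ shows that one cannot take $\varepsilon=0$.

\subsection{The Kakeya estimate in $\R^3$}

\begin{theorem}[Wang--Zahl \cite{WZ}; see {\cite[Theorem 1.1]{GWZ}}]\label{thm:WZ}
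For every $\epsilon>0$ there is $\eta>0$ such that the following holds for small $\d$. Let $\mathbb T$ be a set of $\d$-tubes in the unit ball of $\R^3$ such that every convex set $K$ contains at most $\d^{-\eta}|K|\d^{-2}$ of them. If $Y(T)\subset T$ and $|Y(T)|\ge\d^\eta|T|$, then $|\bigcup Y(T)|\ge\d^{\epsilon}\d^2\#\mathbb T$.
\end{theorem}

For a box $K\subset\R^3$ with sides at least $\d$, put $[K]=|K|\d^{-3}$.

\begin{cor}\label{cor:WZ}
Let $\nu$ be a measure on lines in $\R^3$, of total mass $m$, such that the lines in any such box $K$ have measure at most $\Delta[K]$. If each line spends time $\gtrapprox1$ in a set $E'$ of $\d$-cubes, then $\#E'\gtrapprox m/\Delta$.
\end{cor}

\begin{proof}
If $\d m/\Delta<1$, a single line gives the bound. Otherwise sample $\lceil\d m/\Delta\rceil$ lines independently from $\nu/m$. The expected number in $K$ is $\lesssim|K|\d^{-2}$. By Chernoff's inequality and a union bound over $\d^{-O(1)}$ boxes, we can arrange that every convex set $K$ contains $\lessapprox|K|\d^{-2}$ of the corresponding $\d$-tubes. Discard repetitions and apply Theorem \ref{thm:WZ}.
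\end{proof}

\subsection{Finding planes}

\begin{lemma}\label{lem:planes}
Under the hypotheses of Theorem \ref{thm:hyperplane}, there is a random quadruple $(Q,b,b',\Pi)$, consisting of a cube of $E$, two slopes and a $2$-plane, such that:
\begin{enumerate}[label=(\roman*)]
\item $\P(Q=Q_0,\ (b,b')\in V)\lessapprox(\sigma_{Q_0}\times\sigma_{Q_0})(V)/\#E$ for all $Q_0$ and $V$;
\item $|b-b'|\gtrapprox1$, and the lines through $Q$ with slopes $b$ and $b'$ are near $\Pi$;
\item $\P(Q=Q_0\mid\Pi)\lessapprox\d^2$ for all $Q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\zeta>0$ and put $\rho=\d^{1-\zeta}$. Let $\kappa\le\zeta$ be as in the definition of sparseness. We prove the lemma with distance $O(\rho)$ in (ii). Letting $\zeta\to0$ slowly then gives the statement.

\emph{Slicing.} For $h\in[0,1]^2\cap\d\mathbb Z^2$ put $\pi_h(v)=v_3-h_1v_1-h_2v_2$. For uniformly random $h$ and bounded $v$,
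\begin{equation}\label{eq:proj}
\P(|\pi_h(v)|\le C\d)\lesssim \d/(\d+|v|).
\end{equation}
Given $h$, partition the lines into \emph{slices} according to the $\d$-intervals containing $\pi_h(a)$ and $\pi_h(b)$. The lines of a slice $\Sigma$ lie within $O(\d)$ of a hyperplane $H_\Sigma$. We identify $H_\Sigma$ with $\R^3$ by deleting the coordinate $v_3$. Each cube is met by lines from $O(1/\d)$ slices.

Consider $(\ell,t)\in Y$, with cube $Q$, slope $b$ and slice $\Sigma$. Call this pair \emph{good} for $h$ if:
\begin{enumerate}[label=(\alph*)]
\item $\sigma_Q\{b'\in D(b,r):|\pi_h(b'-b)|\le\d\}\lessapprox\d r^\varepsilon$ for all $r\ge\d$;
\item at most $\d^{\kappa/4}(\rho/\d)^3$ cubes of $E$ lie within $O(\d)$ of $H_\Sigma$ and within $O(\rho)$ of $Q$.
\end{enumerate}
By \eqref{eq:broad} and \eqref{eq:proj}, the left side of (a) has expectation $\lessapprox\d r^\varepsilon$. For (b), a cube at distance $s$ from $\ell$ is counted with probability $\lesssim\d/(\d+s)$. Cubes with $s\ge\d^{\kappa/2}\rho$ contribute $\lesssim\d^{\kappa/2}(\rho/\d)^3$ in expectation, by sparseness. The others contribute $\lesssim(\rho/\d)(\d^{\kappa/2}\rho/\d)^2$. By Markov's inequality, each pair is good for all but a proportion $o(1)$ of the $h$. So for at least half of the $h$, the good pairs carry half the measure of $Y$. Fix such an $h$.

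\emph{Grouping.} Discard the lines whose good times have measure less than $\frac14(\nu\times dt)(Y)$. The remaining good pairs have measure $\gtrapprox1$. Let $E_\Sigma$ be the set of cubes containing good points of lines in $\Sigma$. Then $\sum_\Sigma\#E_\Sigma\lesssim\#E/\d$.

We use the greedy choice of densest convex sets from \cite{WZ}. Let $\Delta$ be the supremum of $\nu(\mc G)/[K]$, where $\mc G$ is the set of remaining lines of one slice whose images lie in a box $K\subset\R^3$. Remove a \emph{group} $\mc G$ with $\nu(\mc G)\ge\Delta[K]/2$. Repeat until half of the good pairs have been removed.

At each step, Corollary \ref{cor:WZ} summed over the slices gives $\#E/\d\gtrapprox1/\Delta$. Hence
\begin{equation}\label{eq:group}
\nu(\mc G)\gtrapprox\d[K]/\#E .
\end{equation}
Applied to $\mc G$ alone, the corollary shows that the good points of $\mc G$ occupy $\gtrapprox[K]$ cubes. If all sides of $K$ exceeded $\rho$, covering $K$ by $\rho$-balls would contradict (b). So the lines of $\mc G$ lie within $O(\rho)$ of a plane $\Pi\subset H_\Sigma$.

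Let $g(Q)$ be $\#E$ times the measure of the good pairs of $\mc G$ in $Q$. We have $g(Q)\lessapprox\d$ by (a), and $\sum_Qg(Q)\gtrapprox\d[K]$ by \eqref{eq:group}. Also $g$ is supported on $O([K])$ cubes. So half of $\sum_Qg(Q)$ comes from \emph{heavy} cubes, in which $g(Q)\gtrapprox\d$.

By (a), there is $r_0\gtrapprox1$ such that, for any good pair in a heavy cube $Q$, at least half of $g(Q)$ comes from slopes at distance at least $r_0$ from its slope. In particular $K$ contains two lines crossing at angle $\gtrapprox1$, so $[K]\gtrapprox\d^{-2}$.

\emph{Sampling.} Choose an admissible $h$ uniformly. Choose a good pair from a heavy cube of its group, with probability proportional to $\nu\times dt$. This defines $Q$, $b$ and $\Pi$. Then choose a second good pair from the same group and cube, whose slope $b'$ satisfies $|b-b'|\ge r_0$.

Property (ii) holds by construction. Given the group, each cube has probability $\lessapprox1/[K]\lessapprox\d^2$, which gives (iii). Given $h$, the law of $(Q,b,b')$ is
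\[
\lessapprox\frac{1}{\d\,\#E}\,\mathbf 1_{|\pi_h(b-b')|\le\d}\,\mathbf 1_{|b-b'|\ge r_0}\,d\sigma_Q(b)\,d\sigma_Q(b').
\]
Averaging over $h$ with \eqref{eq:proj} gives (i).
\end{proof}

\subsection{Finding hyperplanes}

Call a plane \emph{rich} if $\gtrapprox\d^{-2}$ cubes of $E$ are near it. Call a hyperplane \emph{rich} if $\gtrapprox\d^{-3}$ cubes of $E$ are near it. The plane $\Pi$ in Lemma \ref{lem:planes} is rich, by (iii). By (ii), so is the plane through the centre of $Q$ spanned by the slopes $b,b'$.

\begin{proof}[Proof of Theorem \ref{thm:hyperplane}]
\emph{Step 1: filling the planes.} Take $(Q,b,b',\Pi)$ from Lemma \ref{lem:planes}. Choose $(v,t)\in Q$, $u\in[0,1]$ and $e\in D(0,\d)$ uniformly and independently. Let $\ell_1$ be the line through $(v,t)$ with slope
\begin{equation}\label{eq:pencil}
b_1=b+u(b'-b)+e,
\end{equation}
and let $m_1$ be the law of $(\ell_1,t)$. Let $\nu_1$ be the law of a line chosen uniformly among the lines near the random plane $\Pi$.

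The lines near $\Pi$ form a set of volume $\lessapprox\d^4$ in the parameter space $\R^6$, and $\ell_1$ is one of them. Given $\Pi$, the point $(v,t)$ has density $\lessapprox\d^{-2}$ by (iii). Given the point as well, $b_1$ has density $\lessapprox\d^{-2}$ by (ii). Hence $m_1$ has density $\lessapprox1$ with respect to $\nu_1\times dt$. Let $Y_1$ be the set where this density is at least $1/2$. Then $(\nu_1\times dt)(Y_1)\gtrapprox1$.

Let $\sigma^1_Q$ be the slope measures of $(\nu_1,Y_1)$. By (i), $\sigma_Q^1$ is $\lessapprox$ the image under \eqref{eq:pencil} of $\sigma_Q\times\sigma_Q$, restricted to $|b-b'|\gtrapprox1$, with $u$ and $e$ uniform.

Suppose $b_1\in D(b_0,r)$ with $r\ge\d$. This confines $u$ to a set of measure $\lessapprox r$. Moreover, either $|b-b_0|\le r^{1/2}$, or $b'$ lies within $O(r^{1/2})$ of the line through $b$ and $b_0$. So $\sigma^1_Q(D(b_0,r))\lessapprox r^{1+\varepsilon/2}$, and $(\nu_1,Y_1)$ is $(\varepsilon/2)$-broad on $E$.

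\emph{Step 2: many lines lie in rich hyperplanes.} Apply Lemma \ref{lem:planes} to $(\nu_1,Y_1)$. It shows that the triples $(Q,b_1,b_1')$ spanning a rich plane have measure $\gtrapprox1$ for $\frac1{\#E}\sum_Q\sigma_Q^1\times\sigma_Q^1$. Write $b_1$ as in \eqref{eq:pencil}. By broadness of $\sigma^1_Q$, we can also require $b_1'$ to be at distance $\gtrapprox1$ from the line through $b$ and $b'$.

By Fubini's theorem, there is a set of $(Q,b)$, of measure $\gtrapprox1$ for $\frac1{\#E}\sum_Q\sigma_Q$, with the following property. One can fix $b',e,b_1'$ so that $\gtrapprox\d^{-1}$ values of $u$, pairwise $\d$-separated, give rich planes.

These planes share the line of slope $b_1'$ through the centre of $Q$. They are all near the hyperplane through that centre spanned by the slopes $b,b',b_1'$. Each of them is near $\gtrapprox\d^{-2}$ cubes of $E$ at distance $\gtrapprox1$ from the common line, and each such cube is near $\lessapprox1$ of the planes. So the hyperplane is rich. We conclude that lines of total $\nu$-measure $\gtrapprox1$ are near rich hyperplanes.

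\emph{Step 3: counting hyperplanes.} Assign to each such line a rich hyperplane from a finite $\d$-net. This gives a measure $\mu$ on hyperplanes, of mass $\gtrapprox1$. Let $\Delta$ be the maximum of $\mu(\mc A)/r$ over balls $\mc A$ of dyadic radius $r\ge\d$ in the space of hyperplanes.

Two hyperplanes at distance $r$ are both near $\lessapprox\d^{-2}/(\d+r)$ cubes of $E$. For a set $\mc A$ of hyperplanes, let $E_{\mc A}$ be the set of cubes of $E$ near some member of $\mc A$. C\'ordoba's Cauchy--Schwarz argument \cite{Cor} gives
\[
(\mu(\mc A)\d^{-3})^2\lessapprox\#E_{\mc A}\cdot\d^{-2}\Delta\,\mu(\mc A),
\qquad\text{so}\qquad \#E_{\mc A}\gtrapprox\mu(\mc A)\d^{-4}/\Delta .
\]
Taking all hyperplanes gives $\Delta\gtrapprox\d^{-4}/\#E$. Now take a ball $\mc A$ attaining $\Delta$, of radius $r$. Then a slab of thickness $\lessapprox r$ contains $\gtrapprox r\d^{-4}$ cubes of $E$. Since $E$ is sparse, $r\approx\d$. The lines assigned to $\mc A$ are therefore near one hyperplane, and their measure is $r\Delta\gtrapprox\d^{-3}/\#E$.
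\end{proof}

\section{A high-low estimate in $\R^4$}\label{sec:highlow}

Fix a smooth function $\chi\ge0$ on $\R^3$ with integral $1$, positive exactly on the open unit ball. Put $\chi_w=w^{-3}\chi(\cdot/w)$ and, as in \cite{MWZ}, $\varphi_w=\chi_w*\chi_{w/2}$. Convolutions act on the space variable only.

Let $f:\R^4\to[0,1]$ be supported in $D(0,CL)\times[0,L]$. Let $\nu$ be a probability measure on lines with slopes in $[0,1)^3$, and define
\[
B(w)=\frac1L\iint_0^L(f*\varphi_w)(\ell(t),t)\,dt\,d\nu(\ell).
\]
For a set $\theta$ of slopes, write $\nu(\theta)=\nu\{b(\ell)\in\theta\}$.

\begin{lemma}\label{lem:highlow}
Let $\alpha,\beta\in(0,1]$, $w\le\alpha L$ and $A,A_0\ge1$. Assume the following.
\begin{enumerate}[label=(\roman*)]
\item For $r\ge\alpha$, the $r$-neighbourhood of any plane in slope space has $\nu$-measure at most $A_0r^\beta$.
\item There is a set $Z$ of pairs with $(\nu\times dt)(Z)\le\kappa L$ such that, for every $t$, every $w$-cube $q$ and every $\alpha$-cube $\theta$,
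\[
\nu\{\ell:\ (\ell,t)\notin Z,\ \ell(t)\in q,\ b(\ell)\in\theta\}\le A(w/L)^3\nu(\theta).
\]
\end{enumerate}
Then $|B(w)-B(2w)|\lesssim\kappa+AA_0\alpha^{\beta/8}$.
\end{lemma}

\begin{proof}
Put $g=f*(\chi_{w/2}-\chi_{2w})$, so that $f*(\varphi_w-\varphi_{2w})=g*\chi_w$. This function is $O(1)$ and has spatial gradient $O(1/w)$. Let $T=w\alpha^{-1/2}$, let $b_\theta$ be the centre of $\theta$, and set
\[
g_\theta(v,t)=\frac1T\int_0^Tg(v+sb_\theta,t+s)\,ds .
\]
For a line with slope in $\theta$, we replace the integrand $g*\chi_w$ by $g_\theta*\chi_w$. Averaging over time shifts costs $O(T/L)$, and changing the slope to $b_\theta$ costs $O(\alpha T/w)$. Both are $O(\alpha^{1/2})$. By (ii) and Cauchy--Schwarz,
\[
|B(w)-B(2w)|\lesssim\kappa+\alpha^{1/2}+AL^{-4}\sum_\theta\nu(\theta)\|g_\theta\|_1
\lesssim\kappa+\alpha^{1/2}+AL^{-2}\Big(\sum_\theta\nu(\theta)\|g_\theta\|_2^2\Big)^{1/2}.
\]
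On the Fourier side,
\[
|\widehat{g_\theta}(\xi,\xi')|\lesssim|\widehat f(\xi,\xi')|\,\min(1,w|\xi|)\,\min\big(1,(T|\xi'+\xi\cdot b_\theta|)^{-1}\big).
\]
By (i), the cubes with $|\xi'+\xi\cdot b_\theta|\le\alpha^{1/4}|\xi|$ have total measure $\lesssim A_0\alpha^{\beta/4}$. For the others, the product of the two minima is at most $\alpha^{1/4}$. So $\sum_\theta\nu(\theta)\|g_\theta\|_2^2\lesssim A_0\alpha^{\beta/4}L^4$, and the lemma follows.
\end{proof}

\section{Final preparations}\label{sec:prep}

\subsection{Configurations}
Let $N$ be a power of two. A \emph{configuration of scale $N$} is a nonempty finite set $X$ of lines with $\ell(0)\in[0,N)^3$ and $b(\ell)\in[0,1)^3$, together with marked times $\tau(\ell)\in[0,N)$, such that
\begin{equation}\label{eq:sep}
|\ell'(\tau(\ell))-\ell(\tau(\ell))|\ge1\qquad\text{for all }\ell'\ne\ell .
\end{equation}
Condition \eqref{eq:sep} is preserved by subtracting a fixed line from every line, and by affine changes of time.

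A sequence of configurations is \emph{full} if $\#X\approx N^4$. If Theorem \ref{thm:main} is false, then a full sequence exists. Indeed, we can pass to a constant fraction of the lines, permute and reflect the coordinates, and rescale, with $N\sim1/\d$.

The next lemma is the four-dimensional form of the plane reduction in \cite[Section 5]{MWZ}.

\begin{lemma}\label{lem:box}
There is an absolute constant $\beta\in(0,1]$ with the following property. Let $X$ be a set of lines satisfying \eqref{eq:sep}, with marked times in an interval $J$. Suppose that $\ell(t)-\ell_0(t)$ lies in a fixed box with sides $1\le r_1\le r_2\le r_3$, for all $\ell\in X$ and $t\in J$. Then
\[
\#X\lesssim r_1r_2r_3^2\,(r_1/r_3)^\beta .
\]
\end{lemma}

\begin{proof}
We may take $\ell_0=0$ and $J=[0,1]$, and use the axes of the box as coordinates. Then $|b_i|\le r_i$. Fix $j\in\{1,2\}$ and a small constant $c$, and cut $J$ into intervals of length $c/r_j$. Sort the lines by the interval containing their marked time, and by their position at the start of that interval. Record the $i$th coordinate of this position to precision $c$ if $i\le j$, and to precision $r_i/r_j$ if $i>j$.

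Within a class, the first $j$ coordinates stay within $1/2$ of each other throughout the interval. Deleting them and rescaling gives a point-line configuration in $[0,1]^{4-j}$ with separation $\gtrsim r_j/r_3$. So Theorem \ref{thm:low} applies to each class.

For $j=2$ there are $O(r_1r_2^3)$ classes, and we get $\#X\lesssim r_1r_2r_3^2(r_2/r_3)^{\gamma_0}$. For $j=1$, first split $X$ into $O((r_3/r_2)^2)$ families with $r_3\sim r_2$, using the third coordinates of $\ell(0)$ and $\ell(1)$. Each family has $O(r_1^4)$ classes, and we get $\#X\lesssim r_1r_2r_3^2(r_1/r_2)^{\gamma_0}$. Take the geometric mean of the two bounds.
\end{proof}

\subsection{Uniformity}
We use the uniform sets and Lipschitz branching functions of \cite{CPZ}, in the following form. Given $m$ partitions of a set $S$ of size $N^{O(1)}$, there is a subset of proportion $(\log N)^{-O(m)}$ on which the nonempty classes of each partition have the same size up to a factor $(\log N)^{O(m)}$.

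To see this, pigeonhole to a subset $S'$ whose elements lie in classes of original size $\sim d_i$ in the $i$th partition. Then repeatedly delete any class of the $i$th partition with fewer than $d_i\#S'/(2m\#S)$ remaining elements. At most half of $S'$ is deleted.

Let $X$ be a full sequence. For $0\le y\le1$ and $0\le x\le z\le\min(1,x+y)$, let $\mc P(x,y,z)$ be the partition of $X$ according to:
\begin{itemize}
\item the interval $J$ of length $N^z$ containing $\tau(\ell)$;
\item the cube of side $N^x$ containing $\ell(t_J)$, where $t_J$ is the left endpoint of $J$;
\item the cube of side $N^{-y}$ containing $b(\ell)$.
\end{itemize}
Here and below, exponents that define partitions are rounded to multiples of $1/k$, where $k\to\infty$ slowly. After enlarging $N$ slightly, $N^{1/k}$ is a power of two. Classes are always understood to be nonempty.

Passing to a subset and a subsequence, we may assume that $X$ is \emph{uniform}. This means that every class of $\mc P(x,y,z)$ has
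\[
\approx N^{3x+z-\Gamma(x,y,z)}
\]
lines, for a function $\Gamma$ that does not depend on $N$. This function is Lipschitz, since changing the parameters by $s$ changes classes by a factor $N^{O(s)}$. It is nondecreasing in each variable. For $y$ this is clear. A class at $x+s$ is covered by $N^{3s}$ classes at $x$, and a class at $z+s$ is covered by $O(N^s)$ classes at $z$.

Define
\[
G(x,y)=\Gamma(x,y,x),\qquad F(x,y)=\Gamma(x,y,x+y),\qquad\Phi(x,y)=F(x,y)-y .
\]
These functions are nondecreasing in $x$, and
\begin{equation}\label{eq:FG}
0\le G(x,y)\le F(x,y)\le G(x+y,y),\qquad G(x,y)\le3y,\qquad0\le\Phi(x,y)\le4x .
\end{equation}
The lower bounds by zero come from Lemma \ref{lem:box}. The bound $G\le3y$ follows by counting classes, since $X$ is full, and $\Phi\le4x$ holds because classes are nonempty.

After a shear and a change of time scale, a class of $\mc P(s,y,s+y)$ is a configuration of scale $N^s$ with $\approx N^{4s-\Phi(s,y)}$ lines. For $s\le x$, the number of slope cubes of side $N^{-y-u}$ that this class meets is
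\begin{equation}\label{eq:slopes}
\lessapprox N^{F(x,y+u)-F(x,y)} .
\end{equation}
Indeed, the class is covered by $O(1)$ classes of $\mc P(x,y,x+y)$, and $\Gamma(x,y+u,x+y)\le F(x,y+u)$.

Call $\lambda$ \emph{regular} if
\[
\omega(y):=G(\lambda,y)-G(\lambda-y,y)=o(y)\qquad\text{as }y\to0 .
\]
Almost every $\lambda$ is regular. By \eqref{eq:FG}, the integral of $\omega(y)/y$ over $\lambda\in[y,1]$ is at most $3y$, which is summable over $y=j^{-2}$. The Lipschitz property handles the intermediate values of $y$.

\subsection{Shadings}
Fix $\lambda\in(0,1/2)$ and put $L=N^\lambda$. Let $X_L$ be a class of $\mc P(\lambda,0,\lambda)$, translated so as to be a configuration of scale $L$. Then $\#X_L\approx L^4$, and every class of $\mc P(x,y,\lambda)$ that meets $X_L$ is contained in it.

A \emph{shading} is a set $S\subset X_L\times\{0,\ldots,L-1\}$ with $\#S\approx L^5$. We partition its pairs $(\ell,t)$ in three ways:
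\begin{itemize}
\item $\mc Q(x,y)$, for $x,y\le\lambda$: by $t$, the $N^x$-cube containing $\ell(t)$, and the $N^{-y}$-cube containing $b(\ell)$;
\item $\mc C(x,y)$, for $x+y\le\lambda$: by the interval $J\ni t$ of length $N^{x+y}$, the $N^x$-cube containing $\ell(t_J)$, and the $N^{-y}$-cube containing $b(\ell)$;
\item by $\ell$ and the interval $J\ni t$ of length $N^z$, for $z\le\lambda$.
\end{itemize}
Along a subsequence, every shading contains one that is \emph{uniform} for all these partitions. For a uniform shading, let the classes of $\mc Q(x,y)$ have size $\approx N^{M(x,y)}$, and define
\[
\Psi(x,y)=3x+\lambda-y-M(x,y).
\]
The derivative $\partial_x\Psi(x,y)$ is the codimension, at scale $N^x$, of the set covered by lines with slope in an $N^{-y}$-cube.

\begin{lemma}\label{lem:psi}
The function $\Psi$ is Lipschitz and has the following properties.
\begin{enumerate}[label=(\roman*)]
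\item $\Psi(x,y)\le2y$ and $\Psi(x,y+s)\le\Psi(x,y)+2s$ for $s\ge0$. The difference $\Psi(x+s,y)-\Psi(x,y)$ is nonnegative and nondecreasing in $y$.
\item $\Psi(x,\lambda-x)=\Phi(x,\lambda-x)$. For $0<y\le\lambda-x$ we have $\partial_x\Psi(x,y)\le\partial_x\Phi(x,\lambda-x)$ whenever both derivatives exist.
\item A class of $\mc C(x,y)$ has $\approx N^{M(x,y)+x+y}$ pairs and involves $\approx N^{M(x,y)}$ lines. It meets $\lessapprox N^{s+M(x,y)-M(x-s,y)}$ classes of $\mc C(x-s,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There are $\lesssim L^4N^{3y-3x}$ classes in $\mc Q(x,y)$, and each splits into at most $N^{3s}$ classes of $\mc Q(x,y+s)$. This gives the first two claims. A class of $\mc Q(x+s,y)$ occupies $\approx N^{M(x+s,y)-M(x,y)}$ cubes of side $N^x$. This number is at most $N^{3s}$, and it can only decrease when the slope cube is refined.

(ii) Suppose $x+y\ge\lambda$. The lines in a class of $\mc Q(x,y)$ come from $O(1)$ classes of $\mc P(x,y,\lambda)$. Conversely, each class of $\mc P(x,y,\lambda)$ meets $O(L)$ classes of $\mc Q(x,y)$. Since $\#S\approx L\#X_L$, it follows that $\Psi(x,y)=\Gamma(x,y,\lambda)-y$. This gives the first claim. With $y'=\lambda-x$, part (i) then gives
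\[
\Psi(x+s,y)-\Psi(x,y)\le\Gamma(x+s,y',\lambda)-\Gamma(x,y',\lambda)\le\Phi(x+s,y')-\Phi(x,y').
\]

(iii) Since $S$ is uniform and $\#S\approx L^5$, a line that appears in an interval $J$ appears at $\approx|J|$ of its times. At each time, a class of $\mc C(x,y)$ is covered by $O(1)$ classes of $\mc Q(x,y)$, and conversely. This proves the first sentence. The classes of $\mc C(x-s,y)$ meeting a given class of $\mc C(x,y)$ lie in $O(1)$ classes of $\mc C(x,y)$. Comparing sizes proves the second.
\end{proof}

\section{Point-line configurations in $\R^4$}\label{sec:proof}

The first lemma says that a full configuration must be unevenly distributed. Its initial estimate follows \cite[Section 5]{MWZ}.

\begin{lemma}\label{lem:uneven}
Let $X$ be a full uniform sequence and let $\lambda\in(0,1/2)$ be regular. For every sufficiently small $y>0$ there is, along a subsequence, a uniform shading with
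\begin{equation}\label{eq:uneven}
\int_0^{\lambda-y}\partial_x\Psi(x,y)\,dx\ge\beta y/32 .
\end{equation}
\end{lemma}

\begin{proof}
Take $y$ so small that $\omega(u)\le\beta u/32$ for all $u\le y$. Call a pair in $X_L\times\{0,\ldots,L-1\}$ \emph{heavy} if its class of $\mc Q(0,y)$, formed in this whole set, has more than $LN^{-G(\lambda,y)+\beta y/16}$ elements.

Suppose the heavy pairs form a shading along a subsequence. Counting classes, a uniform shading inside it has $M(0,y)\ge\lambda-G(\lambda,y)+\beta y/16$. Thus
\[
\Psi(0,y)\le G(\lambda,y)-y-\beta y/16,\qquad
\Psi(\lambda-y,y)\ge G(\lambda,y)-\omega(y)-y,
\]
where the second bound uses Lemma \ref{lem:psi}(ii) and \eqref{eq:FG}. This gives \eqref{eq:uneven}.

Otherwise the heavy pairs have proportion at most $N^{-\kappa}$ for some fixed $\kappa>0$. We show that this is impossible. Let $\nu$ be uniform on $X_L$. Let $f$ be the indicator function of the union of the disjoint cylinders
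\[
D(\ell(\tau(\ell)),1/16)\times\{t\in[0,L]:|t-\tau(\ell)|<1/16\},\qquad \ell\in X_L .
\]
By \eqref{eq:sep}, $B(1/16)\lesssim1/L$.

\emph{Error terms.} For $r\ge1/L$, the lines with slope within $r$ of a plane split into $O(1/r)$ families, each confined to a box with sides $\sim rL,L,L$. By Lemma \ref{lem:box}, hypothesis (i) of Lemma \ref{lem:highlow} holds with $A_0\approx1$. By uniformity, every occupied slope cube $\theta$ of side $N^{-u}$ has $\nu(\theta)\approx N^{-G(\lambda,u)}$.

For $1/16\le w\le LN^{-y}$, apply Lemma \ref{lem:highlow} with $\alpha=N^{-y}$ and $A\approx N^{\beta y/16}$. The set $Z$ consists of the $(\ell,t)$ with $(\ell,\lfloor t\rfloor)$ heavy. We get
\[
|B(w)-B(2w)|\lessapprox N^{-\kappa}+N^{-\beta y/16}.
\]
For $w=LN^{-u}$ with $0<u\le y$, take $\alpha=N^{-u}$ and $Z=\emptyset$. The lines with $\ell(t)\in q$ and $b(\ell)\in\theta$ lie in $O(1)$ classes of $\mc P(\lambda-u,u,\lambda)$. So there are $\lessapprox w^3LN^{-G(\lambda-u,u)}$ of them, and we can take $A\approx N^{\omega(u)}$. Hence
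\[
|B(w)-B(2w)|\lessapprox N^{-\beta u/16}.
\]

\emph{Initial estimate.} Choose $u\in(0,y]$ with $\omega(u)<\min(\kappa,\lambda)$, and put $x=\lambda-u$ and $w=N^x$. Each class of $\mc P(x,u,\lambda)$ has $\gtrapprox w^3LN^{-G(\lambda,u)}$ lines, by monotonicity of $\Gamma$.

The set $X_L$ meets $O((L/w)^4)$ classes of $\mc P(x,0,x)$. So half of its lines lie in classes containing $\gtrapprox w^4$ lines of $X_L$. In such a class, those lines use $\gtrapprox N^{G(x,u)}$ slope cubes of side $N^{-u}$. Each slope cube gives a different class of $\mc P(x,u,\lambda)$ in $X_L$, whose lines pass within $O(w)$ of all the marked points in the class.

Thus half of the marked points are each within $O(w)$ of $\gtrapprox w^3LN^{-\omega(u)}$ lines. It follows that $B(Cw)\gtrapprox N^{-\omega(u)}$ for a suitable power of two $C$.

Summing the errors over dyadic scales, we obtain
\[
N^{-\omega(u)}\lessapprox N^{-\lambda}+N^{-\kappa}+N^{-\beta u/16}.
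\]
This contradicts the choice of $u$.
\end{proof}

In a configuration of scale $W$ with about $W$ slopes, at most about $W$ lines pass through a unit cube. The second lemma improves this by a power.

\begin{lemma}\label{lem:few}
There is an absolute constant $\beta_1\in(0,1)$ such that, for large $W$, no configuration $X$ of scale $W$ has both of the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $r\in[1/W,1]$, the slopes are covered by $W^{\beta_1}/r$ cubes of side $r$.
\item Some $S\subset X\times\{0,\ldots,W-1\}$ with $\#S\ge W^{1-\beta_1}\#X$ has its points $(\ell(t),t)$ covered by $W^{\beta_1}\#X$ unit cubes.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $N=W\to\infty$ in which (i) and (ii) hold with $o(1)$ in place of $\beta_1$. It suffices to show that this sequence is full. Indeed, for a uniform subset, (i) then gives $G(1,y)\le y$. By \eqref{eq:FG}, $\Phi$ vanishes identically. Lemma \ref{lem:psi}(ii) then contradicts Lemma \ref{lem:uneven}.

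Let $E$ be the set of unit cubes in (ii). Let $\Theta$ be the set of centres of the occupied slope cubes of side $1/W$. By Lemma \ref{lem:box}, $O(1)$ lines share both a unit cube and a slope cube. Discard the lines, and then the slope cubes, that carry less than a quarter of the average number of pairs. Each remaining line has $\gtrapprox W$ pairs, each remaining slope cube has $\gtrapprox\#E$ pairs, and $\#\Theta\approx W$.

Fix $\eta\in(0,1)$. Among boxes with sides between $1/W$ and $O(1)$, choose $K$ maximizing $\#(\Theta\cap K)/|K|^\eta$ up to a factor of two. Put $\Theta'=\Theta\cap K$, so that $\#\Theta'\gtrapprox W^{1-3\eta}$.

Choose $b\in\Theta'$ and $e\in D(0,1/W)$ uniformly. For any box $K'$,
\[
\P(b+e\in K')\lesssim(|K'|/|K|)^\eta .
\]
To check this, lengthen the sides of $K'$ by $2/W$ to get $K''$. The probability is $\lesssim\P(b\in K'')|K'|/|K''|$, and the choice of $K$ bounds $\P(b\in K'')$. In particular, four independent copies of $b+e$ span a simplex of volume less than $\vartheta^3|K|$ with probability $O(\vartheta^\eta)$.

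The pairs with slope cube in $\Theta'$ define a bipartite graph between lines and cubes of $E$. It has $\gtrapprox\#\Theta'\#E$ edges. Deleting vertices of small degree leaves a subgraph with half of the edges, in which lines have degree $\gtrapprox W$ and cubes have degree $\gtrapprox\#\Theta'$.

Start at a point $p$ in any cube of this subgraph, and move along four lines in turn. We reach a cube of $E$ within $O(1)$ of
\[
p+\sum_{i=1}^4s_i(b_i,1)
\]
for a proportion $\gtrapprox1$ of all tuples $(b_i,s_i)_{i\le4}$ with $b_i\in\Theta'$ and integers $|s_i|\le W$. Perturbing the $b_i$ by $1/W$ does not affect this. So we can fix perturbed slopes that span a simplex of volume $\gtrapprox|K|$ and admit $\gtrapprox W^4$ choices of $(s_i)$. Let $b_K$ be the centre of $K$, and put
\[
R=\{(sb_K+v,s):\ |s|\le CW,\ v\in CW(K-b_K)\}.
\]
We have shown that $p+R$ contains $\gtrapprox W^4|K|$ cubes of $E$.

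A maximal disjoint family of these sets $p_j+R$ has $\lessapprox\#E/(W^4|K|)$ members. For $t\in[0,W]$, every line of the subgraph lies in some $p_j+4R$. There are $\gtrapprox\#\Theta'\#E/W$ such lines. So one of these sets contains
\[
\gtrapprox W^{1-3\eta}r_1r_2r_3
\]
lines, where $r_1\le r_2\le r_3\lesssim W$ are the sides of $WK$. Lemma \ref{lem:box} gives $W^{1-3\eta}\lessapprox r_3^{1-\beta}r_1^\beta$, so $r_1\gtrapprox W^{1-3\eta/\beta}$. Therefore $\#X\gtrapprox W^{4-12\eta/\beta}$. Since $\eta$ was arbitrary, the sequence is full.
\end{proof}

\begin{cor}\label{cor:few}
Let $X$ be a full uniform sequence.
\begin{enumerate}[label=(\roman*)]
\item For every $x_0\in(0,1/2)$, the set $\{y\in(0,1/2):\Phi(x_0,y)=0\}$ has measure zero.
\item There is a positive measure set of $\lambda\in(0,1/2)$ with the following property. For some $s_0\in(0,\lambda/2)$, every uniform shading satisfies $\Psi(0,\lambda-s)\ge\beta_1s$ for all $s\in(0,s_0]$.
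\end{enumerate}
\end{cor}

\begin{proof}
(i) Otherwise $\Phi(x_0,\cdot)$ is differentiable at one of its zeros $y$. The derivative there vanishes, because $\Phi\ge0$. For small $s$, a class of $\mc P(s,y,s+y)$ is a configuration of scale $W=N^s$ with $\approx W^4$ lines. It satisfies Lemma \ref{lem:few}(i) by \eqref{eq:slopes}. It satisfies Lemma \ref{lem:few}(ii) with $S$ the set of all pairs. This is a contradiction.

(ii) Put $x_1=\beta_1/20$. By \eqref{eq:FG}, $\int_0^{1/2}\partial_y\Phi(x_1,y)\,dy\le\beta_1/5$. So $\partial_y\Phi(x_1,\lambda)<\beta_1/2$ for $\lambda$ in a set of positive measure. For such $\lambda$, small $s$ and $0\le u\le s$,
\[
F(x_1,\lambda-s+u)-F(x_1,\lambda-s)\le u+\tfrac34\beta_1s .
\]
Take a class of $\mc C(s,\lambda-s)$. Its lines rescale to a configuration $X'$ of scale $W=N^s$, which satisfies Lemma \ref{lem:few}(i) by \eqref{eq:slopes}. By Lemma \ref{lem:psi}(iii), the class gives $\gtrapprox W\#X'$ pairs at the new integer times. Their points occupy
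\[
\lessapprox N^{s-M(0,\lambda-s)}\#X'=N^{\Psi(0,\lambda-s)}\#X'
\]
unit cubes. So Lemma \ref{lem:few} forces $\Psi(0,\lambda-s)\ge\beta_1s$.
\end{proof}

The third lemma is where Theorem \ref{thm:hyperplane} enters.

\begin{lemma}\label{lem:apply}
Consider a uniform shading, and suppose that $y>0$ and $\partial_x\Psi(x,y)>0$. Let $s\ge0$ and $y'=\lambda-x-s\ge y$. Then there is $y_1\in[y,y']$ with
\[
\Psi(x,y_1)\le3y,\qquad\beta(y'-y_1)\le3y+3s .
\]
\end{lemma}

\begin{proof}
Let $y_1$ minimize $\Psi(x,u)-yu$ over $u\in[y,y']$. Then $\Psi(x,y_1)\le\Psi(x,y)+y\le3y$, and
\begin{equation}\label{eq:frostman}
M(x,u)\le M(x,y_1)-(1+y)(u-y_1)\qquad\text{for }y_1\le u\le y' .
\end{equation}
Put $h=y'-y_1$. We may assume that $h>0$. Set $\d=N^{-h}$.

Take a class $U$ of $\mc C(x+h,y_1)$. Shear and rescale so that its time interval becomes $[0,1]$ and its position and slope cubes become unit cubes. Let $\nu$ be uniform on the $\approx N^{M(x+h,y_1)}$ lines of $U$. Let $Y$ be the image of $U$, with each integer time $t$ replaced by $[t,t+1)$. Let $E$ be the set of $\d$-cubes containing points of $Y$. Up to bounded overlap, these cubes correspond to classes of $\mc C(x,y_1)$.

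By Lemma \ref{lem:psi}(iii), $(\nu\times dt)(Y)\approx1$ and
\[
\#E\lessapprox N^{h+M(x+h,y_1)-M(x,y_1)} .
\]
For the same reason, for $0<\zeta\le h$, a ball of radius $\d N^\zeta$ meets $\lessapprox N^{4\zeta-\kappa}$ cubes of $E$, where
\[
\kappa=\Psi(x+\zeta,y_1)-\Psi(x,y_1)\ge\Psi(x+\zeta,y)-\Psi(x,y)>0 .
\]
So $E$ is sparse.

Next consider a $\d$-cube and a slope ball of radius $r=N^{y_1-u}\ge\d$. Together they account for $\lessapprox N^{M(x,u)+x+y_1}$ of the $\approx N^{M(x+h,y_1)+x+h+y_1}$ pairs of $U$. By \eqref{eq:frostman} and the bound on $\#E$, this proportion is $\lessapprox r^{1+y}/\#E$. So $(\nu,Y)$ is $y$-broad on $E$.

By Theorem \ref{thm:hyperplane}, some hyperplane is near
\[
\gtrapprox N^{M(x+h,y_1)}\d^{-3}/\#E\gtrapprox N^{M(x,y_1)+2h}=N^{4x+s+3h-\Psi(x,y_1)}
\]
lines. Return to the original coordinates and subtract one of these lines from all of them. During the time interval of $U$, they stay in a box with sides $\approx N^x,N^{x+h},N^{x+h}$. That interval has length $LN^{-s}$, so during $[0,L]$ they stay in a box $O(N^s)$ times larger. By Lemma \ref{lem:box}, there are $\lessapprox N^{4x+4s+3h-\beta h}$ of them. Comparing the two bounds gives $\beta h\le\Psi(x,y_1)+3s$.
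\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the theorem is false, and take a full uniform sequence. For $x_0\in(0,1/2)$ and $y>0$, define
\[
I(\lambda,x_0,y)=\int_{x_0\le x\le\lambda}\mathbf 1_{\Phi(x,\lambda-x)\le9y/\beta}\;\partial_x\Phi(x,\lambda-x)\,dx .
\]
Since $\Phi$ is nonnegative and nondecreasing in $x$, Fubini's theorem and Corollary \ref{cor:few}(i) give
\[
\int_0^{1/2}I(\lambda,x_0,y)\,d\lambda\le\frac{9y}{\beta}\,\big|\{u\in(0,1/2):\Phi(x_0,u)\le9y/\beta\}\big|=o(y)
\]
as $y\to0$. By Fatou's lemma, almost every $\lambda$ satisfies $\liminf_{y\to0}I(\lambda,x_0,y)/y=0$ for all rational $x_0$.

Fix such a $\lambda$ that is also regular, has the property in Corollary \ref{cor:few}(ii), and is such that $\partial_x\Phi(x,\lambda-x)$ exists for almost every $x$. Fix a positive rational $x_0\le\beta s_0/8$. Then choose $y\le\beta_1x_0/4$ so small that Lemma \ref{lem:uneven} applies and
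\[
I(\lambda,x_0,y)<\beta y/32 .
\]
Take the shading provided by Lemma \ref{lem:uneven}, and let $x<\lambda-y$ be a point with $\partial_x\Psi(x,y)>0$.

Suppose first that $x\le x_0$. Apply Lemma \ref{lem:apply} with $s=x_0$. The resulting $y_1$ satisfies $x_0\le\lambda-y_1\le8x_0/\beta\le s_0$. By Lemma \ref{lem:psi}(i) and Corollary \ref{cor:few}(ii),
\[
3y\ge\Psi(x,y_1)\ge\Psi(0,y_1)\ge\beta_1x_0\ge4y,
\]
which is impossible. Hence $x>x_0$.

Now apply Lemma \ref{lem:apply} with $s=0$, so that $y'=\lambda-x$. By Lemma \ref{lem:psi},
\[
\Phi(x,\lambda-x)=\Psi(x,y')\le\Psi(x,y_1)+2(y'-y_1)\le9y/\beta .
\]
So the integrand in \eqref{eq:uneven} vanishes almost everywhere outside the set on which $I(\lambda,x_0,y)$ is computed. On that set it is at most $\partial_x\Phi(x,\lambda-x)$, by Lemma \ref{lem:psi}(ii). Therefore
\[
\int_0^{\lambda-y}\partial_x\Psi(x,y)\,dx\le I(\lambda,x_0,y)<\beta y/32 ,
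\]
which contradicts \eqref{eq:uneven}.
\end{proof}

\end{document}
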